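\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On triple products in $\SL(\F_p)$ and incidences of Lagrangian lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a symmetric generating set of $\SL(\F_p)$. We show that, up to
logarithmic factors, $|A^3|$ is at least $|A|^{7/5}$ if $|A|\le p$, at least
$|A|^{4/3}$ if $|A|\le p^{3/2}$, and at least $\min\{|A|^{5/4},p^3\}$ in all
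cases. Hence either $A^3=\SL(\F_p)$ or $|A^3|\gg|A|^{1+1/8}$. The previous
growth exponent, due to Rudnev and Shkredov, was $\frac1{20}$. We also give
examples with $|A^3|\ll|A|^{3/2}$ at every size between $p$ and $p^2$.

The main tool is a bound for the number of pairs $y,y'$ in a subset of
$\SL(\F_p)$ with a prescribed value of $\tr(y^{-1}y')$. It follows from a
Guth--Katz type estimate for Lagrangian lines in positive characteristic,
which we prove by the polynomial method of Lewko and Miao--Xie.
\end{abstract}

\section{Introduction and main results}

How fast must a generating set of a finite matrix group grow when it is
multiplied by itself? The survey \cite{HaH} explains how this question governs
diameters and expansion of Cayley graphs. The subject began with the following
theorem \cite{HH}, quoted in the form it takes when combined with
\cite{Go}, \cite{NP}.

\begin{theorem}[Helfgott]\label{t:helf}
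There is $\delta>0$ such that every symmetric generating set $A$ of
$\SL(\F_p)$ satisfies $A^3=\SL(\F_p)$ or $|A^3|\gg|A|^{1+\delta}$.
\end{theorem}

We write $G=\SL(\F_p)$, $\F$ for the algebraic closure of $\F_p$, and
\[
K[A]=|A^3|/|A|.
\]
The symbols $\ll,\gg$ hide absolute constants. The symbols $\lesssim,\gtrsim$
also hide a fixed power of the logarithm of the size of the set in question.
All our statements are trivial for bounded $p$, so we take $p$ to be large.

Kowalski \cite{Ko} showed that $\delta=\frac1{1512}$ is admissible. Rudnev and
Shkredov \cite{RS} obtained $\delta=\frac1{20}$, which to our knowledge has
remained the best value. Both proofs find growth in a long product, by
Larsen--Pink inequalities and a pivot argument, and lose heavily in returning
to $A^3$. In the other direction, Button and Roney-Dougal \cite{BR} found sets
of $64$ elements with $K[A]\approx|A|^{0.3012}$, and sets of about $p^2/2$
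elements with $K[A]\ll|A|^{1/2}$.

\medskip
Our main result is as follows.

\begin{theorem}\label{t:main}
Let $A$ be a symmetric generating set of $G$.
\begin{itemize}
\item[(i)] If $|A|\le p$, then $K[A]\gtrsim|A|^{2/5}$.
\item[(ii)] If $|A|\le p^2$, then $K[A]\gtrsim\min\{|A|^{1/3},p^{1/2}\}$.
\item[(iii)] In all cases, $|A^3|\gtrsim\min\{|A|^{5/4},p^3\}$.
\end{itemize}
\end{theorem}

In particular, large sets with $|A|\le p^{3/2}$ grow with a larger exponent
than the $64$-element sets of \cite{BR}. In the exact form of
Theorem~\ref{t:helf}, without logarithms, we obtain the following.

\begin{corollary}\label{c:dich}
If $A$ is a symmetric generating set of $G$, then either $A^3=G$ or
$K[A]\gg|A|^{1/8}$.
\end{corollary}

The value $\frac18$ is dictated by sets of size close to $p^{8/3}$, the
threshold above which Gowers' theorem gives $A^3=G$. Any larger exponent in
Corollary~\ref{c:dich} would lower that threshold for symmetric sets.

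The next corollary improves the exponent $5.13$ of \cite{RS}.

\begin{corollary}\label{c:diam}
Let $d=\log_{7/5}3\approx3.27$. The Cayley graph of $G$ with respect to a
symmetric generating set $A$ has diameter $\ll(\log|G|/\log|A|)^d$.
\end{corollary}

The upper bound $\frac12$ of \cite{BR} holds in a whole range of sizes.

\begin{proposition}\label{p:ex}
For every $N$ with $p\le N\le p^2$ there is a symmetric generating set $A$ of
$G$ with $N\ll|A|\ll N$ and $|A^3|\ll N^{3/2}$.
\end{proposition}

We conjecture that $|A^3|\gg\min\{|A|^{3/2},p^3\}$ for all symmetric
generating sets. Theorem~\ref{t:main} falls short of this. We prove the
conjectured bound only when a positive proportion of $A$ lies in a coset of a
Borel subgroup, as it does in Proposition~\ref{p:ex}; see Lemma~\ref{l:borel}.

\subsection*{More on traces and incidences}

Regard $\tr(y^{-1}y')$ as a distance between $y,y'\in G$. The maps
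$y\mapsto cyd$ are isometries, so $A^3$ contains the $|A|^2$ isometric copies
$cAd$ of $A$. Our proofs exploit this and stay inside $A^3$. They rest on the
following single distance estimate, in which a \emph{line} is a coset of the
centraliser of a non-central element.

\begin{theorem}\label{t:trace}
Let $X\subseteq G$, $|X|=n\ge2$, and $\tau\in\F_p$. Suppose that every coset of
a unipotent subgroup contains at most $M$ points of $X$. If $\tau=0$, suppose
the same of every line. Then
\[
|\{(y,y')\in X\times X:\ \tr(y^{-1}y')=\tau\}|\ \lesssim\ n^{3/2}+\frac{n^2}p+Mn .
\]
\end{theorem}

Part (ii) of Theorem~\ref{t:main} follows by showing that a suitable distance
occurs $\gg|A|^2$ times in $A^3$, in the spirit of Elekes \cite{El}. For part
(i) we count solutions of $cad=c'ad'$ on average over $a$, as in Kaufman's
proof of the projection theorem \cite{Ka}. A solution forces two distances to
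be equal and confines $a$ to a line. Lines with many points of $A$ are
controlled by the Szemer\'edi--Trotter theorem in characteristic $p$, recently
proved by Lewko \cite{Le} and by Miao and Xie \cite{MX}. On the way we get a
power-saving energy bound in $G$; for the affine group such a bound is due to
Petridis, Roche-Newton, Rudnev and Warren \cite{PRRW}.

Zahl \cite{Za} observed that single distance problems in three dimensions can
be turned into problems about intersecting lines. He obtained the exponent
$\frac32$ for unit distances over fields in which $-1$ is not a square. In
general many lines may pass through one point, and Rudnev \cite{R2} obtained
the exponent $\frac85$ in that situation. The next theorem deals with such
points. Fix a non-degenerate alternating form on $\F^4$, and call a line of
$\PP^3(\F)$ \emph{Lagrangian} if the form vanishes on the corresponding
two-dimensional subspace.

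\begin{theorem}\label{t:lag}
There is an absolute $c>0$ such that, for any $n\le cp^2$ Lagrangian lines and
any $k\ge2$, the number of points lying on at least $k$ of the lines is
$\ll n^{3/2}/k^2+n/k$.
\end{theorem}

Over the reals a bound of this shape, for general lines not concentrated in
planes or reguli, is due to Guth and Katz \cite{GK}. Koll\'ar's version
\cite{Kol} in positive characteristic has $k^{3/2}$ in place of $k^2$. Our
proof carries over to three dimensions Lewko's device of adding a slope
variable and converting incidences into order of contact. It also uses the
splitting of the auxiliary polynomial from \cite{MX}. Both ideas are explained
in \cite{Yu}.

\section{Growth in $\SL(\F_p)$}\label{s:growth}

In this section we assume Theorem~\ref{t:trace}, which is proved in
Section~\ref{s:lag}.

\subsection{Background}

The centraliser $T(u)$ of a non-central $u\in G$ is the intersection of $G$
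with the linear span of $1$ and $u$. It is a maximal torus, or $\pm U$ with $U$
a unipotent subgroup. We call these subgroups \emph{directions}. Distinct
directions meet in $\{\pm1\}$. A direction $T$ is determined by its set
$\Fix T$ of one or two fixed points in $\PP^1(\F)$.

Lines are the non-empty intersections of $G$ with two-dimensional spaces of
matrices, and have at most $2p$ points. The natural map $G\to\PP^3(\F_p)$ is at
most two-to-one and takes lines into projective lines. Elements $x$ and
$x'\ne\pm x$ lie on exactly one line, namely $xT(x^{-1}x')$. For non-central
$u$ and any $v$, the solutions $a$ of $a^{-1}ua=v$ form a line or the empty set.

For a line $\ell=gT=T'g$ put $R(\ell)=\Fix T$ and $L(\ell)=\Fix T'$. We say
that $\ell$ \emph{sends $x$ to $z$} if $gx=z$ for all $g\in\ell$. Thus $\ell$
sends $R(\ell)$ onto $L(\ell)$, and sends no other point anywhere. A
\emph{Borel coset} is a set $\{g\in G:gx=z\}$, with $x,z\in\PP^1(\F)$.

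\medskip
By \cite[Theorem~1]{Le}, a set $\cP$ of points and a set $\cL$ of lines in
$\F^2$ have at most
\[
3(|\cP||\cL|)^{2/3}+|\cP|+|\cL|+2|\cP||\cL|/p
\]
incidences. Generic projection and dyadic summation give an absolute $C_0\ge4$
with the following property. Let $X$ be a set of $N$ points, in $G$ or in a
projective space over $\F_p$, with at most $M$ on a line, and let
$m\ge C_0\max\{1,N/p\}$. Then
\begin{equation}\label{e:ST}
|\{\ell:|X\cap\ell|\ge m\}|\ll\frac{N^2}{m^3}+\frac Nm,
\qquad
\sum_{\ell:\,|X\cap\ell|\ge m}|X\cap\ell|^2\ll\frac{N^2}m+NM .
\end{equation}

We use two standard consequences of quasirandomness \cite{Go}, \cite{BNP},
\cite{NP}. For $X,Y\subseteq G$ and an absolute $C$,
\begin{equation}\label{e:qr}
|XY|\gg\min\{p^3,|X||Y|/p^2\},\qquad X^3=G\ \text{ if }\ |X|\ge Cp^{8/3}.
\end{equation}
Finally, inclusion--exclusion gives the following fact.
\begin{itemize}
\item[$(*)$] If subsets of an $n$-element set have size at least $k\ge2\sqrt n$
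and pairwise share at most one element, then there are at most $2n/k$ of them.
\end{itemize}

\subsection{Lemmata}

The first two lemmata are of Larsen--Pink type, with $|A^3|$ in place of a
longer product. They are the only place where we use that $A$ generates $G$.

\begin{lemma}\label{l:borel}
Let $A$ be a symmetric generating set and $n=|A^3|$. Every line contains
$O(n^{1/2})$ points of $A$, and every Borel coset contains $O(n^{2/3})$.
\end{lemma}

\begin{lemma}\label{l:clean}
With $A$ and $n$ as above, there is a symmetric $B\subseteq A$ with
$|A\setminus B|\ll n^{2/3}$ such that every line contains $O(n^{1/3})$ points
of $B$.
\end{lemma}

The remaining lemmata correspond to the three parts of Theorem~\ref{t:main}.

\begin{lemma}[Main lemma]\label{l:main}
Let $B\subseteq G$ be symmetric, $|B|=N\le p$, with $O(\sqrt N)$ points on every
line. Put
\[
W=|\{(a,c,c',d,d')\in B^{\times5}:cad=c'ad'\}|,\qquad
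E=|\{(b_1,\dots,b_4)\in B^{\times4}:b_1b_2=b_3b_4\}|.
\]
Then $W\lesssim N^{18/5}$ and $E\lesssim N^{14/5}$.
\end{lemma}

\begin{lemma}\label{l:dir}
Let $B\subseteq G$ be symmetric, $|B|=N\le100p^2$, with $O(\sqrt N)$ points on
every line and $O(N^{14/15})$ in every Borel coset. If $N$ is large enough,
there is a non-central $u\in B^2$ with $\tr u\ne0$ such that $B$ meets $\gg N$
left cosets of $T(u)$.
\end{lemma}

\begin{lemma}\label{l:large}
If $A\subseteq G$ is symmetric and $|A|\ge100p^2$, then
$|A^2|\gtrsim(p^3|A|)^{1/2}$.
\end{lemma}

\subsection{Proofs}

We first deduce the results of the introduction, and then prove the lemmata.

\subsection*{Proof of Theorem \ref{t:main}}

Let $N=|A|$ and $n=|A^3|$. We may assume that $N$ is large and $n\le N^{7/5}$.
The set $B$ of Lemma~\ref{l:clean} then has $|B|\ge N/2$. It has
$O(n^{1/3})=O(\sqrt N)$ points on each line and, by Lemma~\ref{l:borel},
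$O(n^{2/3})=O(N^{14/15})$ points in each Borel coset.

\medskip
{\sf Part (i).} Since $|BaB|\le n$ for every $a\in B$, the Cauchy--Schwarz
inequality gives $W\ge|B|^5/n$. Lemma~\ref{l:main} yields $n\gtrsim N^{7/5}$.

\medskip
{\sf Part (ii).} We allow $N\le100p^2$. Take $u=ba^{-1}$, with $a,b\in B$, from
Lemma~\ref{l:dir}, and put $\tau=\tr u\ne0$. Choose $C\subseteq B$ with
$|C|\gg N$ whose elements lie in distinct left cosets of $T(u)$. Consider the
pairs
\begin{equation}\label{e:pairs}
(y,y')=(cad,\,cbd)\in A^3\times A^3,\qquad c\in C,\ d\in B .
\end{equation}
They are distinct, because $y'y^{-1}=cuc^{-1}$ determines $c$. All of them have
$\tr(y^{-1}y')=\tau$.

A coset of a unipotent subgroup has the form $H=\{y:yv=w\}$ with non-zero
$v,w\in\F_p^2$. Call it \emph{heavy} if it contains more than $2\sqrt n$ points
of $A^3$. By $(*)$ there are at most $\sqrt n$ heavy cosets. We claim that, for
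each of them, $O(n)$ of the pairs \eqref{e:pairs} have $y\in H$.

Write $H=\{g(1+tJ):t\in\F_p\}$, where $J$ is nilpotent with kernel spanned by
$v$. On $H$ we have
\[
\tr(y^{-1}y')=\tr(g^{-1}y')-t\tr(Jg^{-1}y'),
\]
and the coefficient of $t$ vanishes only if $y'v$ is parallel to $w$. So there
are at most $n$ pairs for which $y'v$ is not parallel to $w$. For the other
pairs, $v$ is an eigenvector of $y^{-1}y'=d^{-1}(a^{-1}b)d$. Hence $d$ lies in
one of at most two Borel cosets, which leaves $O(n^{2/3})$ choices. Given $d$,
the equation $c(adv)=w$ confines $c$ to a line, which leaves $O(n^{1/3})$
choices. This proves the claim. The same argument applies with $y'\in H$.

Thus $O(n^{3/2})$ pairs \eqref{e:pairs} have a member in a heavy coset. To the
rest of $A^3$ apply Theorem~\ref{t:trace} with $M=2\sqrt n$. This gives
\[
N^2\lesssim n^{3/2}+n^2/p,
\]
that is, $n\gtrsim\min\{N^{4/3},Np^{1/2}\}$.

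\medskip
{\sf Part (iii).} If $N\le100p^2$, the last bound gives $n\gtrsim N^{5/4}$.
Otherwise Lemma~\ref{l:large} and \eqref{e:qr} give
\[
n\gg\min\{p^3,|A^2|N/p^2\}\gtrsim\min\{p^3,N^{3/2}p^{-1/2}\}
\ge\min\{p^3,N^{5/4}\}.\eqno\Box
\]

\subsection*{Proof of Corollaries \ref{c:dich} and \ref{c:diam}}

Suppose that $A^3\ne G$, so that $|A|\ll p^{8/3}$ by \eqref{e:qr}. If
$|A|\ge p^{7/3}$, two applications of \eqref{e:qr} give
$|A^3|\gg p^3\gg|A|^{9/8}$. If $|A|<p^{7/3}$, then Theorem~\ref{t:main}(iii)
gives $|A^3|\gtrsim|A|^{5/4}$. This proves Corollary~\ref{c:dich}.

For Corollary~\ref{c:diam} we may assume that $1\in A$. Replacing $A$ by a
bounded power, we may also assume that $|A|$ exceeds a large constant. Put
$x_k=\log|A^{3^k}|$. While $x_k\le\log p$, Theorem~\ref{t:main}(i) gives
\[
x_{k+1}\ge\tfrac75x_k\bigl(1-O(x_k^{-1}\log x_k)\bigr).
\]
The $x_k$ grow geometrically, so the product of the last factors is $\gg1$ and
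$x_k\gg(7/5)^kx_0$. Hence $|A^{3^k}|>p$ for some
$k\le\log_{7/5}(\log|G|/\log|A|)+O(1)$. By Corollary~\ref{c:dich}, $O(1)$
further triplings give $G$.\hfill$\Box$

\subsection*{Proof of Proposition \ref{p:ex}}

Let $\gamma$ generate $\F_p^*$, and let $\Lambda=\{\gamma^i:|i|\le\sqrt N/3\}$.
Put
\[
A_0=\left\{\begin{pmatrix}\lambda&\mu\\0&\lambda^{-1}\end{pmatrix}:
\lambda\in\Lambda,\ \mu\in\pm\Lambda\right\},\qquad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad A=A_0\cup\{\pm w\}.
\]
The set $A$ is symmetric and $N\ll|A|\ll N$. It generates $G$, since it
contains $w$ and a non-trivial upper triangular unipotent matrix. The sets
$A_0^2$ and $A_0^3$ have $O(|\Lambda|p)=O(N^{3/2})$ elements. An element of
$A_0wA_0$ has the form
\[
\begin{pmatrix}\mu\lambda'&*\\ \lambda'/\lambda&\mu'/\lambda\end{pmatrix},
\]
and is determined by the three displayed entries, which lie in $\pm\Lambda^2$.
So $|A_0wA_0|\ll|\Lambda|^3\ll N^{3/2}$. Triple products with at least two
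factors $\pm w$ give only $O(N)$ elements.\hfill$\Box$

\subsection*{Proof of Lemma \ref{l:borel}}

Let $X=A\cap gT$. Some $a\in A$ does not normalise $T$. Then
$T\cap aTa^{-1}=\{\pm1\}$, so $n\ge|XaX^{-1}|\ge|X|^2/2$.

Now let $X=\{g\in A:gx=z\}$ be non-empty. Choose $a,a'\in A$ with
$x_1:=ax\ne x$ and $z_1:=a'z\ne z$. For $g,h\in X$ the product $gah^{-1}$ takes
$z$ to $gx_1$. Fixing one $g$ for each value of $gx_1$ and varying $h$, we get
$n\ge|Xx_1||X|$. In the same way the products $g^{-1}a'h$ give
$n\ge|X^{-1}z_1||X|$.

The $g\in X$ with $gx_1=z_1$ lie on a line. Any other $g\in X$ is determined up
to sign by the pair $(gx_1,g^{-1}z_1)$, since we then know its values at the
three distinct points $x$, $x_1$, $g^{-1}z_1$. Hence
$|X|\le2(n/|X|)^2+O(n^{1/2})$, and $|X|\ll n^{2/3}$.\hfill$\Box$

\subsection*{Proof of Lemma \ref{l:clean}}

Call a line \emph{rich} if it contains more than $16n^{1/3}$ points of $A$. We
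claim that any rich lines $\ell_1,\ell_2,\ell_3$, not necessarily distinct,
satisfy one of the following:
\begin{itemize}
\item[(a)] $L(\ell_2)=R(\ell_1)$;
\item[(b)] $R(\ell_2)=L(\ell_3)$;
\item[(c)] $\ell_2$ sends a point of $L(\ell_3)$ to a point of $R(\ell_1)$.
\end{itemize}
Write $\ell_1=g_1T_1$ and $\ell_3=T_3g_3$. Let the vectors $v_1,v_2$ represent
$\Fix T_1$ and let $w_1,w_2$ represent $\Fix T_3$, with a repetition if there is
only one fixed point. The quadratic form
\[
\psi(x)=\det(v_1,xw_1)\det(v_2,xw_2)
\]
satisfies $\psi(t_1xt_3)=\psi(x)$ for $t_1\in T_1$, $t_3\in T_3$.

Suppose that $\psi$ is not a multiple of $\det$ on the $\F$-span of $\ell_2$.
Then $\psi$ takes each value at most four times on $\ell_2$. If
$xT_3x^{-1}=T_1$, then $\psi(x)$ is $0$ or $\det(v_1,v_2)\det(w_1,w_2)$, so this
happens for at most eight $x\in\ell_2$. We can therefore find at least
$|A\cap\ell_2|/8$ elements $x\in A\cap\ell_2$ with $xT_3x^{-1}\ne T_1$ that lie
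in distinct double cosets $T_1xT_3$. The sets $(A\cap\ell_1)x(A\cap\ell_3)$ are
disjoint, and each has at least $\frac12|A\cap\ell_1||A\cap\ell_3|$ elements.
This gives $|A^3|>n$, a contradiction.

So $\psi=\alpha\det$ on the span of $\ell_2$. If $\alpha=0$, one factor of
$\psi$ vanishes there identically, and (c) holds. Let $\alpha\ne0$. Write
$R(\ell_2)=\{r_1,r_2\}$, and let $\ell_2$ send $r_i$ to $l_i$. Up to scaling, the
singular matrices in the span are one with image $l_1$ and kernel $r_2$, and one
with image $l_2$ and kernel $r_1$; they coincide if $r_1=r_2$. After
relabelling, the first factor of $\psi$ vanishes at the first matrix and the
second factor at the second. Thus, as points of $\PP^1(\F)$,
\[
(v_1=l_1\ \text{ or }\ w_1=r_2)\qquad\text{and}\qquad(v_2=l_2\ \text{ or }\ w_2=r_1).
\]
Each of the four combinations gives (a), (b) or (c). The claim is proved.

If there are no rich lines, take $B=A$. Otherwise fix a rich line $\ell$, put
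$\Xi=L(\ell)\cup R(\ell)$, and let $\ell'$ be any rich line. The claim for
$(\ell',\ell',\ell')$ shows that $\ell'$ sends a point of
$L(\ell')\cap R(\ell')$ to a point of the same set. The claim for
$(\ell,\ell',\ell)$ now shows, in each of the three cases, that $\ell'$ sends a
point of $\Xi$ to a point of $\Xi$. So all rich lines lie in the symmetric set
$\{g:g\Xi\cap\Xi\ne\varnothing\}$, a union of at most $16$ Borel cosets. Remove
this set from $A$ and apply Lemma~\ref{l:borel}.\hfill$\Box$

\subsection*{Proof of Lemma \ref{l:main}}

Let $r(u)$ be the number of representations of $u$ as a product of two elements
of $B$. By symmetry it is also the number of representations as $c'^{-1}c$, or
as $d'd^{-1}$. Hence
\[
W=\sum_{a\in B}\sum_u r(u)\,r(a^{-1}ua),\qquad E=\sum_ur(u)^2 .
\]
Also $E$ is the number of solutions of $cad=y$ with all variables in $B$. The
Cauchy--Schwarz inequality in $(a,y)$ gives
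\begin{equation}\label{e:EW}
E\le NW^{1/2}.
\end{equation}
Theorem~\ref{t:trace} gives
\[
\nu:=\max_\tau\sum_{\tr v=\tau}r(v)\lesssim N^{3/2}.
\]
Since lines have $O(\sqrt N)$ points of $B$, \eqref{e:ST} shows that for
$m\ge C_0$ there are $O(N^2/m^3)$ lines with at least $m$ points. These lines
carry $O(N^2/m^2)$ incidences with $B$, and $O(N^2/m)$ pairs of points of $B$.

The terms of $W$ with $u=\pm1$ contribute at most $2N^3$. The substitution
$(a,u)\mapsto(a^{-1},a^{-1}ua)$ exchanges the two factors, so at the cost of a
factor $2$ we keep only the terms with $r(a^{-1}ua)\le r(u)$.

For a direction $T$ put $r(T)=\sum_{u\in T\setminus\{\pm1\}}r(u)$. Let
$\kappa(T)\ge1$ be the least power of two with $r(T)\le\kappa(T)N$. Split the
non-central $u\in B^2$ into $O(\log^2N)$ classes
\[
S=\{u:\ \rho\le r(u)<2\rho,\ \ \kappa(T(u))=\kappa\}.
\]
Fix a non-empty class and put $P=\sum_{u\in S}r(u)$. Then
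\begin{equation}\label{e:P}
P\rho\le E,\qquad P\kappa\ll N^2 .
\end{equation}
The first bound is clear, and so is the second if $\kappa<4C_0$. For larger
$\kappa$, note that $r(T)>\kappa N/2$ counts pairs of points of $B$ in a common
left coset of $T$. Cosets with fewer than $\kappa/4$ points account for at most
half of them. So $P$ is at most twice the number of pairs on lines with at
least $\kappa/4$ points, which is $O(N^2/\kappa)$.

Let $W_S$ be the sum of the remaining terms with $u\in S$, and let $m\ge C_0$.
Given $u$ and $v=a^{-1}ua$, the element $a$ ranges over the points of $B$ on one
line $T(u)a$, and $\tr v=\tr u$. So the terms with $|B\cap T(u)a|<m$ contribute
at most $mP\nu$. For the other terms, fix the incidence formed by $a$ and the
line $Ta$, and sum over $u\in S\cap T$. Each incidence contributes at most
$2\rho\cdot\kappa N$. Therefore
\[
W_S\ll mP\nu+\rho\kappa N^3/m^2 .
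\]
Optimising over $m\ge C_0$ and using \eqref{e:P}, we obtain
\[
W_S\ll P\nu+\bigl(P\rho\cdot P\kappa\cdot\nu^2N^3\bigr)^{1/3}
\lesssim N^{7/2}+(EN^8)^{1/3}.
\]
Summing over the classes and using \eqref{e:EW} gives
$W\lesssim N^{7/2}+N^3W^{1/6}$. Hence $W\lesssim N^{18/5}$, and then
$E\lesssim N^{14/5}$ by \eqref{e:EW}.\hfill$\Box$

\subsection*{Proof of Lemma \ref{l:dir}}

By a \emph{pair} we mean $(x,x')\in B\times B$ with $x'\ne\pm x$. Its direction
is $T(x^{-1}x')$. Let $r(T)$ be the number of pairs with direction $T$.

It suffices to find $\gg N^2$ pairs among which each direction occurs $O(N)$
times. Indeed, by Theorem~\ref{t:trace} we may discard those with
$\tr(x^{-1}x')=0$. The remaining pairs have $\gg N$ distinct directions. As
$\sum_Tr(T)\le N^2$, one of these directions has $r(T)\ll N$. By
Cauchy--Schwarz, $B$ meets $\gg N$ of its left cosets.

Put $\mu=N/p$. We choose absolute constants in the following order: $\varepsilon$
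small, then $m_0$ large and $\eta$ small, then $\mu_0$ large. If $\mu\le\mu_0$,
then by \eqref{e:ST} half of all pairs lie on lines with $O(1)$ points of $B$,
and these pairs will do. We are likewise done if $\varepsilon N^2$ pairs lie on
lines with fewer than $m_0$ points. Assume that neither is the case. We shall
find a plane that contains $\gg N$ points of $B$.

\medskip
Consider the lines with between $m$ and $2m$ points of $B$, where
$m_0\le m\le\mu$. At least half of the $p+1$ planes of $\PP^3(\F_p)$ through such
a line contain at most $4\mu\le400p$ points of $B$. By \eqref{e:ST}, a plane
$\pi$ of this kind contains $\ll|B\cap\pi|(\mu/m^3+1/m)$ of our lines. Since
$\sum_\pi|B\cap\pi|\ll p^2N$, the number of these lines is
$\ll N^2/m^3+pN/m$. So the lines with between $m_0$ and $\eta\mu$ points carry
$O(N^2/m_0+\eta N^2)$ pairs. By \eqref{e:ST} again,
\begin{equation}\label{e:top}
\text{the lines with at least $C_0\mu$ points carry }\ O(N^2/\mu+N^{3/2})=O(N^2/\mu)\ \text{ pairs.}
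\end{equation}
Call a line \emph{ordinary} if it has between $\eta\mu$ and $C_0\mu$ points of
$B$. We have shown that all but $O(\varepsilon N^2)$ pairs lie on ordinary lines.

Call $(c,a,b)\in B^{\times3}$ \emph{good} if the three points are not collinear,
the three lines joining them are ordinary, and at least half of the points of
$B$ on the line $ab$ are joined to $c$ by ordinary lines. A random triple fails
one of the first two conditions with probability $O(\varepsilon)$. Given an
ordinary line $ab$, the point $a$ is uniformly distributed on it up to a factor
$2$. So by Markov's inequality the third condition also fails with probability
$O(\varepsilon)$. Fix $c$ that lies in at least $N^2/2$ good triples $(c,a,b)$.

Project from $c$. The ordinary lines through $c$ become a set $Q$ of points of
$\PP^2(\F_p)$, with $|Q|\ll p/\eta$. Each good triple gives two distinct points
of $Q$, on a line that contains at least $\eta\mu/4$ points of $Q$. Any two
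points arise from at most $(C_0\mu)^2$ triples. If $k$ is the maximum number of
collinear points of $Q$, then \eqref{e:ST} gives
\[
p^2\ll\frac{|Q|^2}{\eta\mu}+|Q|k\ll\frac{p^2}{\eta^3\mu}+\frac{pk}\eta .
\]
Since $\mu_0$ is large, $k\gg\eta p$. So some plane $\pi$ through $c$ contains
$\gg\eta^2N$ points of $B$.

\medskip
Write $\pi=\{g:\tr(hg)=0\}$. If $h$ were singular, $\pi\cap G$ would be a Borel
coset, contrary to the hypothesis. So $h$ is invertible. Let $\mathfrak t$ be the
linear span of a direction $T$, and let $\mathfrak t^\perp$ be its orthogonal
complement under the form $\tr(xx')$. If $gT\subset\pi$, then
$hg\mathfrak t\subseteq\mathfrak t^\perp$, with equality by dimension. Hence
$\pi$ contains at most one left coset of $T$.

By \eqref{e:top}, there are $\gg\eta^4N^2$ pairs in $\pi$ on lines with fewer
than $C_0\mu$ points of $B$. Each direction occurs among them at most
$(C_0\mu)^2\ll N$ times, as required.\hfill$\Box$

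\subsection*{Proof of Lemma \ref{l:large}}

Let $N=|A|$. Each point of $\PP^3(\F_p)$ lies on $p^2+p+1$ of its
$(p^2+1)(p^2+p+1)$ lines. So the mean of $|A\cap\ell|$ is $m=N/(p^2+1)$, and
counting pairs gives
\[
\sum_\ell(|A\cap\ell|-m)^2\le2N(p^2+p+1).
\]
The lines with at least $2m$ points therefore carry at most
$8N(p^2+p+1)\le N^2/4$ pairs. Thus at least $N^2/2$ pairs $(c,c')$ with
$c'\ne\pm c$ lie on lines with fewer than $2m$ points of $A$. Let $n_\tau$ be the
number of these with $\tr(c^{-1}c')=\tau$, and let $s_\tau$ be the number of
elements of $A^2$ with trace $\tau$.

The elements $u=c^{-1}c'$ and $v=c'c^{-1}$ lie in $A^2$ and have equal traces.
They determine the line through $c$ and $c'$, which is $\{g:gug^{-1}=v\}$. Hence
$n_\tau\le2ms_\tau^2$. Theorem~\ref{t:trace} with $M=2p$ gives
$n_\tau\lesssim N^2/p$. So
\[
|A^2|=\sum_\tau s_\tau\ge\frac{\sum_\tau n_\tau}{(2m\max_\tau n_\tau)^{1/2}}
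\gtrsim(p^3N)^{1/2}.\eqno\Box
\]

\section{Lagrangian lines}\label{s:lag}

\subsection{Incidence theorems}

We quote two results on $\PP^3(\F)$, both valid for $n\ll p^2$.

The first is Rudnev's theorem \cite{R}. A set of at most $n$ points, at most $M$
of them collinear, has $O(n^{3/2}+Mn)$ incidences with a set of at most $n$
planes.

The second is de Zeeuw's form \cite[Lemma~3.1]{dZ} of a theorem of Guth, Katz
and Koll\'ar. Take two disjoint families of at most $n$ lines, and suppose that
no quadric surface, reducible or not, contains $s$ lines of each family. Then
$O(n^{3/2}+sn)$ points lie on a line of each family.

We also use B\'ezout's inequality with multiplicities \cite[\S12.3]{Fu}.

\subsection{Proof of Theorem \ref{t:lag}}

We may take the form on vectors $(x_0,x,y,z)$ to be
$x_0z'-zx_0'+xy'-yx'$. The symplectic group is irreducible, and transitive both
on points and on Lagrangian lines. After applying a generic element, all
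intersection points of our lines lie in the chart $x_0=1$, and none of the lines
meets $\{x_0=x=0\}$. The lines then have the form
\begin{equation}\label{e:line}
t\mapsto(t,\ st+b,\ bt+c).
\end{equation}
We identify such a line with the triple $(s,b,c)$ and call $s$ its slope.
Through a point $q=(x,y,z)$ there is exactly one line of each slope $s$, namely
\begin{equation}\label{e:ray}
(s,\ y-sx,\ z-xy+sx^2).
\end{equation}
It is tangent to the vector field $X+sY$, where
\[
X=\partial_x+y\partial_z,\qquad Y=\partial_y-x\partial_z,\qquad[X,Y]=-2\partial_z .
\]
These operators do not increase degrees.

We need two lemmata, valid over any extension of $\F$. Both adapt the pruning
argument for the joints problem \cite{KSS}, \cite{Qu}. In them $\cL$ is a finite
set of lines \eqref{e:line}, $\cP$ is a finite set of points, and $I(\cP,\cL)$ is
the number of incidences.

\begin{lemma}\label{l:surf}
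If a non-zero polynomial of degree at most $D<p$ vanishes on $\cP$, then
$I(\cP,\cL)\le D|\cL|+|\cP|$.
\end{lemma}

\begin{proof}
Repeatedly delete lines with at most $D$ remaining points, and points on at most
one remaining line. It suffices to show that nothing survives. Suppose
otherwise, and let $V\ne0$ be the space of polynomials of degree at most $D$
that vanish at the surviving points.

Each $f\in V$ vanishes on the surviving lines. So at each surviving point
$(X+sY)f=0$ for two values of $s$, and hence $Xf,Yf\in V$. It follows that
$\partial_zf\in V$, and then that $\partial_xf,\partial_yf\in V$. A non-zero
element of $V$ of least degree thus has zero gradient. As $D<p$, it is a
constant, which is impossible.
\end{proof}

\begin{lemma}\label{l:dual}
Let $Q(s,b,c)$ be a non-zero polynomial of degree less than $p$ that vanishes on
$\cL$. Suppose that, for all $(x,y,z)$, the value of $Q$ at \eqref{e:ray} has
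degree at most $e$ in $s$. Then $I(\cP,\cL)\le e|\cP|+2|\cL|$.
\end{lemma}

\begin{proof}
The degree condition says that $Q$ has degree at most $e$ on every affine line
with a direction of the form $(1,-x,x^2)$. This condition is invariant under
translations, so it passes to partial derivatives.

Repeatedly delete points on at most $e$ remaining lines, and lines with at most
two remaining points. Suppose that something survives. Among the non-zero
polynomials that satisfy the degree condition and vanish on the surviving
lines, let $Q'$ have least degree. For each surviving point, $Q'$ vanishes at
\eqref{e:ray} for more than $e$ values of $s$, hence for all $s$. So at each
surviving line, $(\partial_s-x\partial_b+x^2\partial_c)Q'=0$ for three distinct
values of $x$. Hence the partial derivatives of $Q'$ vanish on the surviving
lines, and by minimality they are zero. As $\deg Q'<p$, the polynomial $Q'$ is a
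constant, which is impossible.
\end{proof}

We turn to the theorem. Let $\cP$ be the set of points on at least $k$ of the
$n$ lines. If $k\ge2\sqrt n$, use $(*)$.

Next let $2\le k<8$, and suppose that $\cP$ has a subset of size
$m=\lceil Cn^{3/2}\rceil$. This subset lies on a surface of degree
$D\ll m^{1/3}$, and $D<p$ if $c$ is small in terms of $C$. Lemma~\ref{l:surf}
gives $m\le Dn$, which is false for large $C$.

So assume that $8\le k<2\sqrt n$, and put $e=\lfloor k/8\rfloor$.

\medskip
{\sf The auxiliary polynomial.} Choose $d\ll(n/k)^{1/2}$ with
$\binom{d+3}3(e+1)>n(d+1)$. As $c$ is small, $d+4e<p$. By counting parameters,
there is a non-zero polynomial $S(x,y,z,s)$, of degree at most $d$ in $(x,y,z)$
and at most $e$ in $s$, such that
\[
S(t,st+b,bt+c,s)\equiv0\qquad\text{for each of our lines }(s,b,c).
\]
We say that $S$ \emph{kills} these lines. Each line is killed by an irreducible
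factor of $S$.

Let $\partial=X+sY$. In the coordinates $(t,b,c,s)$ of \eqref{e:line} this is
differentiation in $t$, and every factor of $S$ has degree at most $d$ in $t$.
Let $S_0$ be the product of the distinct irreducible factors $h$ of $S$ with
$\partial h=0$, and let $f$ be the product of the other distinct irreducible
factors. Let $\cP_0$ be the set of points of $\cP$ on at least $k/2$ lines killed
by $S_0$. Every point of $\cP_1=\cP\setminus\cP_0$ is on at least $k/2$ lines
killed by $f$.

Since $d<p$, the polynomial $S_0$ does not depend on $t$. So it equals
$Q(s,b,c):=S_0(0,b,c,s)$, which has degree at most $d+e$. The value of $Q$ at
\eqref{e:ray} is $S_0(x,y,z,s)$, of degree at most $e$ in $s$.
Lemma~\ref{l:dual} gives $\frac k2|\cP_0|\le e|\cP_0|+2n$, so $|\cP_0|\ll n/k$.

\medskip
{\sf Order of contact.} Let $q=(x,y,z)\in\cP_1$, and expand
\[
f\bigl(q+u(1,s,y-sx),\,s\bigr)=\sum_jf_j(s)u^j .
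\]
The coefficient $f_j$ has degree at most $e+j$. It vanishes at the slopes of at
least $k/2\ge4e$ lines. Hence $f_j=0$ for $j<3e$.

From now on regard $f$ as a polynomial in $(x,y,z)$ over the algebraic closure
$\Bbbk$ of $\F(s)$. Call the lines \eqref{e:line} in $\Bbbk^3$ whose slope is the
transcendental element $s$ \emph{leaves}. We have shown that $f$ vanishes to
order at least $3e$ along the leaf through each point of $\cP_1$. Distinct
points of $\cP_1$ lie on distinct leaves, by \eqref{e:ray}.

The polynomials $f$ and $\partial f$ are coprime. Indeed, if an irreducible
factor $h$ of $f$ in $\F[x,y,z,s]$ divided $\partial f$, it would divide
$\partial h$. Comparing degrees, $\partial h=\lambda h$ with $\lambda\in\F[s]$.
Then $0=\partial^{d+1}h=\lambda^{d+1}h$, so $\partial h=0$, contrary to the
definition of $f$. Coprimality over $\Bbbk$ follows by Gauss's lemma.

So the common zero set $Z\subset\Bbbk^3$ of $f,\partial f,\dots,\partial^ef$ has
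dimension at most one. It contains $\cP_1$. We count the points of $\cP_1$ on its
components.

\medskip
{\sf Isolated points.} At $q\in\cP_1$, each of $f,\dots,\partial^ef$ vanishes to
order at least $e$ along the leaf. If $q$ is isolated in $Z$, it is therefore an
isolated zero, of multiplicity at least $e$, of three generic linear
combinations of these polynomials. By B\'ezout there are at most
$d^3/e\ll n^{3/2}/k^{5/2}$ such points.

\medskip
{\sf Leaves.} The curves in $Z$ are components of $\{f=\partial f=0\}$. So at
most $d^2$ of them are leaves, and these contain at most $d^2\ll n/k$ points of
$\cP_1$.

\medskip
{\sf Other curves.} Let $\Gamma\subseteq Z$ be an irreducible curve that is not a
leaf, with prime ideal $\mathfrak p$. There is $g\in\mathfrak p$ with
$\partial g\notin\mathfrak p$. Otherwise all $\partial^jf$ would lie in
$\mathfrak p$. By Taylor's formula, as $d<p$, both $f$ and $\partial f$ would
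then vanish on the surface swept out by the leaves meeting $\Gamma$, contrary to
coprimality.

In the local ring at $\mathfrak p$, with maximal ideal $\mathfrak m$, consider the
ideals
\[
\mathfrak q_i=\{h:\ h,\partial h,\dots,\partial^{i-1}h\in\mathfrak m\},\qquad1\le i\le e .
\]
Since $\partial^i(g^i)\equiv i!\,(\partial g)^i$ modulo $\mathfrak m$, we have
$g^i\in\mathfrak q_i\setminus\mathfrak q_{i+1}$ for $i<e$. Also
$f,\partial f\in\mathfrak q_e$. So $f$ and $\partial f$ meet with multiplicity at
least $e$ along $\Gamma$. By B\'ezout, the total degree $\Delta$ of these curves
is at most $d^2/e\ll n/k^2$.

It takes at most $(D+1)\Delta$ linear conditions to make a polynomial of degree
$D$ vanish on all of them. So they lie on a surface of degree
$D\ll\sqrt n/k$, and $D<p$. If they contain $m$ points of $\cP_1$, then
Lemma~\ref{l:surf} gives $(k-1)m\le Dn$. Hence $m\ll n^{3/2}/k^2$. Adding the
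four contributions proves the theorem.\hfill$\Box$

\subsection{Proof of Theorem \ref{t:trace}}

First let $n\le cp^2/2$. If $\tau=0$, apply Rudnev's theorem to the points
$y'\in X$ and the planes $\{g:\tr(y^{-1}g)=0\}$, $y\in X$. So let $\tau\ne0$.

For a matrix $y$, let $\ell_y\subset\PP^3(\F)$ be the line given by the graph
$\{(v,yv):v\in\F^2\}$. It is Lagrangian for the form $\det(v,v')-\det(w,w')$ on
pairs $(v,w)$ if and only if $\det y=1$. For $y,y'\in G$ and $\lambda\in\F^*$,
\begin{equation}\label{e:meet}
\ell_y\cap\ell_{\lambda y'}\ne\varnothing\iff\det(y-\lambda y')=0
\iff\tr(y^{-1}y')=\lambda+\lambda^{-1}.
\end{equation}
Let $k(q)$ be the number of lines $\ell_y$, $y\in X$, through a point $q$. The
matrices $y\in G$ with $yv=w$ lie in a coset of a unipotent subgroup, so
$k(q)\le M$. The Lagrangian lines in a plane all pass through the point
orthogonal to that plane. Hence a plane contains at most $M$ of the lines
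$\ell_y$. Theorem~\ref{t:lag} and dyadic summation give
\begin{equation}\label{e:sq}
\sum_{q:\,k(q)\ge2}k(q)^2\ll n^{3/2}\log n+Mn .
\end{equation}
By \eqref{e:meet} with $\lambda=1$, this settles the case $\tau=2$. For $\tau=-2$
apply the same bound to $X\cup(-X)$.

Now let $\tau=\lambda+\lambda^{-1}\ne0,\pm2$, so that $\lambda^2\ne1$. The lines
$\ell_{\lambda y}$, $y\in X$, form a second family, disjoint from the first. It is
the image of the first under a projective map, so its multiplicities $k'(q)$
also satisfy \eqref{e:sq}, and it has at most $M$ lines through any point or in
any plane. The number we want is $\sum_qk(q)k'(q)$. By \eqref{e:sq}, the points
with $\max\{k(q),k'(q)\}\ge2$ contribute $O(n^{3/2}\log n+Mn)$. The other points
are counted by de Zeeuw's lemma, once we show that no quadric contains $2M+5$
lines of each family.

This is clear for cones and for unions of two planes. Suppose that a smooth
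quadric contains five lines of each family. One ruling contains three lines
$\ell_{y_1},\ell_{y_2},\ell_{y_3}$. A ruling is a plane conic in Pl\"ucker
coordinates, and being Lagrangian is a linear condition. So all lines of this
ruling are Lagrangian, and none belongs to the second family. The opposite
ruling therefore contains three lines $\ell_{\lambda y'_j}$, and
\[
\tr(y_i^{-1}y_j')=\tau\qquad(1\le i,j\le3).
\]
The lines $\ell_{y_i}$ are pairwise skew, so the differences of the $y_i$ are
non-singular. An affine line through three points of $G$ lies in
$\{\det=1\}$ and has a singular direction. Hence the $y_i$ are affinely
independent, and so are the $y_j'$. Since $\tau\ne0$, the displayed equations
show that any linear relation among the $y_i$ has coefficients summing to zero.
So the $y_i$ are linearly independent. But then the same equations confine the
$y_j'$ to an affine line, a contradiction.

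Finally let $n>cp^2/2$. Apply what has been proved, with $M=2p$, to a random
subset of $X$ of size $\lfloor cp^2/2\rfloor$. This subset has $O(p^3\log p)$
pairs with the given trace. Each pair of distinct elements of $X$ lies in it
with probability $\gg p^4/n^2$. So $X$ has $O(n+n^2p^{-1}\log p)$ such
pairs.\hfill$\Box$

\end{document}
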